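\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The Combinatorial Types of Hyperbolic Polyhedra of Finite Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a polyhedral graph and a set $S$ of its vertices, we determine when the graph can be realized by a convex polyhedron with $S$ on the unit sphere and all other vertices strictly inside. Equivalently, we classify the combinatorial types of convex hyperbolic polyhedra of finite volume, with their cusps marked. The answer is a system of linear inequalities, and it can be tested in polynomial time. The two extreme cases, with no vertex or every vertex on the sphere, are the theorems of Steinitz and Rivin.

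The main step is an existence theorem for polyhedra with prescribed dihedral angles. It allows obtuse angles, and finite and ideal vertices of any degree.
\end{abstract}

\maketitle

\section{Introduction}

Steiner asked in 1832 which combinatorial types of convex polyhedra can be inscribed in a sphere. Steinitz showed that some types cannot, and Rivin \cite{Ri} settled the question by a system of linear inequalities. For inscribable triangulations, Luo--Wu--Zhu \cite{LWZ} went on to find the topology of the space of inscribed realizations.

When a type is not inscribable, one may ask which of its vertices can be put on a sphere enclosing the polyhedron. Gr\"unbaum--Jucovi\v c \cite{GJ} began to study the number of such vertices in 1974. In the Klein model of $\mathbb H^3$, a polyhedron in the closed unit ball is a hyperbolic polyhedron of finite volume, and its vertices on the sphere are its cusps. This paper determines the possible sets of cusps.

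\begin{theorem}\label{informal}
The existence of a convex hyperbolic polyhedron of finite volume with a given graph and a given set of ideal vertices is equivalent to the solvability of an explicit system of linear inequalities. It can be decided in polynomial time.
\end{theorem}

Let $G=(V,E)$ be a \emph{polyhedral graph}, that is, a simple $3$-connected planar graph with at least four vertices. For $U\subset V$, denote by $\delta U$ the set of edges with exactly one end in $U$, and write $\delta v$ for $\delta\{v\}$. The set $\delta U$ is a \emph{bond} if its two sides $U$ and $V\setminus U$ are nonempty and connected. It is \emph{nontrivial} if each side has at least two vertices. Thus nontrivial bonds are the non-facial cycles of the dual graph. For $\theta\in\R^E$, denote by $\theta(\delta U)$ the sum of $\theta$ over $\delta U$, and by $\theta(U,W)$ its sum over the edges between disjoint sets $U$ and $W$. All dihedral angles in this paper are exterior angles.

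\subsection{Inscribable sets of vertices}
Call $S\subset V$ \emph{inscribable} if $G$ is the graph of a convex polyhedron whose vertices in $S$ lie on the unit sphere and whose other vertices lie in the open unit ball.

Every set of at most two vertices is inscribable, by Steinitz's theorem (see \cite{RG}). For two vertices, choose planes which touch the polyhedron only at these vertices. A projective map makes both planes orthogonal to the segment joining the two vertices, and we can then squeeze the polyhedron towards this segment. For larger sets, Theorem \ref{informal} takes the following precise form.

\begin{theorem}\label{main}
A set $S\subset V$ with $|S|\ge3$ is inscribable if and only if there is $\theta\in(0,\pi)^E$ such that
\begin{enumerate}
\item[(A)] $\theta(\delta v)=2\pi$ for $v\in S$, and $\theta(\delta v)<2\pi$ for $v\notin S$, and
\item[(B)] $\theta(\delta U)>2\pi$ for every nontrivial bond with vertices of $S$ on both sides.
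\end{enumerate}
\end{theorem}

For $S=V$ this is Rivin's theorem. Andreev \cite{An} classified the polyhedra of finite volume whose interior angles are not obtuse. This assumption forces finite vertices to have degree $3$ and ideal vertices to have degree at most $4$. Rivin--Hodgson \cite{RH} and Rivin \cite{Ri} described all compact and finite volume polyhedra by their polar metrics, but that description does not prescribe the graph.

\subsection{Polyhedra with prescribed dihedral angles}
The weights in Theorem \ref{main} need not be the angles of a polyhedron. In the presence of finite vertices, the angles of a fixed combinatorial type can form a non-convex set, as D\'iaz \cite{Di} showed. We prove that the weights are realized as angles when (B) is imposed on all bonds.

\begin{theorem}\label{angles}
Let $|S|\ge3$, and suppose that $\theta\in(0,\pi)^E$ satisfies \textup{(A)} and
\begin{enumerate}
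\item[(B$'$)] $\theta(\delta U)>2\pi$ for every nontrivial bond.
\end{enumerate}
Then there is a convex hyperbolic polyhedron of finite volume with graph $G$, ideal vertex set $S$ and dihedral angles $\theta$.
\end{theorem}

Apart from the theorems of Andreev and Rivin, the closest results are those of Bao--Bonahon \cite{BB}, who allow any degree but no finite vertices, and of Zhou \cite{Zh}, who treats compact trivalent polyhedra with certain obtuse angles. Like Zhou, we combine a compactness statement with topological degree. This is a form of Andreev's continuity method which needs no rigidity theorem along the way. Our compactness argument works with limits of convex cones and a Crofton formula, and it applies to vertices of any degree.

\subsection{Connection between the two theorems}
A bond which violates (B$'$) but not (B) surrounds a cluster of finite vertices. We contract such clusters until Theorem \ref{angles} applies, and then restore them at a very small scale. The degree argument lets us keep $S$ on the sphere while doing so. One bipartite configuration resists this reduction. In that case we restore the cluster at an ideal vertex, and show that it is forced into the ball.

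\subsection{Organization}
Section 2 introduces polyhedral cones in Minkowski space and recalls two known theorems. Section 3 computes the degree of the angle map. Section 4 treats contractions. Section 5 proves the main theorems, and Section 6 gives consequences and examples.

\section{Dihedral angles of polyhedral cones}

\subsection{Cones in Minkowski space}
Give $\R^4$ the form $\ip xy=-x_0y_0+x_1y_1+x_2y_2+x_3y_3$. Let $C$ be the open future cone, whose rays are the points of $\mathbb H^3$, and let $\bar C$ be its closure. Two nonzero vectors of $\bar C$ satisfy $\ip xy\le0$, with equality only if they span the same null ray.

A \emph{realization} of $G$ is a cone $K\subset\R^4$ over a convex $3$-polytope with graph $G$. Its vertices are rays spanned by vectors $p_v$, its edges are $2$-dimensional, and its faces are $3$-dimensional. The realizations form a smooth manifold $R(G)$ of dimension $|E|+6$. This fact is due to Steinitz, and its proof is recalled in Lemma \ref{chord}.

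Call $K$ \emph{visible} if every edge meets $C$. Each face $f$ then has a spacelike unit normal $N_f$ with $\ip{N_f}{K}\le0$. The dihedral angle $\theta_e\in(0,\pi)$ between adjacent faces is given by $\cos\theta_e=\ip{N_f}{N_g}$.

\begin{lemma}\label{basic}
Let $K$ be visible, with dihedral angles $\theta$.
\begin{enumerate}
\item[(a)] The sum $\theta(\delta v)$ is less than, equal to or greater than $2\pi$ according as $p_v$ is timelike, null or spacelike.
\item[(b)] If $y\ne0$ lies on an edge not incident to $v$, then $y+\mu p_v\in C$ for some $\mu\ge0$.
\item[(c)] If $\theta(\delta t)\ge2\pi$ for two vertices $t$, then no $p_v$ lies in $-\bar C$.
\item[(d)] If $u\neq v$ and $p_u,p_v$ are spacelike unit vectors, then $p_u+p_v\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The link of $v$ is a compact convex spherical, Euclidean or hyperbolic polygon in the three cases. Its exterior angles are the $\theta_e$ with $e\in\delta v$, so (a) is the Gauss--Bonnet formula.

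Choose a point $x_i\in C$ on each edge at $v$. The tangent cone of $K$ at $p_v$ is generated by the $x_i$ and $\pm p_v$. Hence $y=\sum\lambda_ix_i-\mu p_v$, where the $\lambda_i\ge0$ are not all zero. If $\mu<0$, then an edge containing $y$ must contain $p_v$. This proves (b).

If $p_v\in-\bar C$, then (b) puts every other vertex in $C$, so (c) follows from (a). In (d), part (b) gives $\ip{p_u}{p_v}<-1$. The $\mu$ for which $p_u+\mu p_v$ is timelike therefore form an interval containing $1$, and all these vectors lie in $C$.
\end{proof}

Let $M(G)$ be the space of visible realizations modulo the isometries of $\mathbb H^3$. The normals $N_f$ span $\R^4$, so the action is free and proper. Hence $M(G)$ is a manifold of dimension $|E|$, and the angles define a continuous map
$$\Theta:M(G)\to\R^E.$$

We regard $M(G)$ as a subset of $R(G)$ by the following continuous normalization. Choose a directed edge and an adjacent face. Move the directed geodesic of this edge and the half-space of this face to fixed positions, with the face on a fixed side of the geodesic. Then translate along the geodesic until the unique minimum of $\sum_f\ip{N_f}{x}^2$ on it lies at a fixed point.

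We also need a Crofton formula. Let $0\ne\xi\in\bar C$. The form is positive semidefinite on $\xi^\perp$. Let $\eta$ be uniformly distributed on the unit sphere of a maximal positive definite subspace of $\xi^\perp$, which has dimension $3$ or $2$. Then for unit vectors $N,N'\in\xi^\perp$,
\begin{equation}\label{crofton}
\arccos\ip N{N'}=\pi\cdot\operatorname{Prob}\big(\ip N\eta\ip{N'}\eta<0\big).
\end{equation}

\subsection{Two known theorems}
Bao--Bonahon proved that a hyperideal polyhedron is determined by its graph and its angles. Their conditions for existence ask for angle sums of at least $2\pi$ on dual cycles, with equality only around a vertex, and of more than $\pi$ on certain dual paths with at least two edges. We need only a range of angles in which these conditions are automatic. In this range all vertices are hyperideal, by Lemma \ref{basic}(a).

\begin{theorem}[\cite{BB}]\label{BB}
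Every point of $(2\pi/3,\pi)^E$ has exactly one preimage under $\Theta$.
\end{theorem}

Let $P$ be a convex hyperbolic polyhedron of finite volume. Its \emph{polar dual} $P^\circ$ is the piecewise spherical complex of outward unit normals to $P$ at points of $\mathbb H^3$. The $1$-skeleton of $P^\circ$ is the dual graph, with edge lengths $\theta_e$, and there is a $2$-cell for each finite vertex. So $P^\circ$ is a sphere with one open disk removed for each ideal vertex.

\begin{theorem}[Charney--Davis \cite{CD}; see also \cite{RH,Ri}]\label{CD}
Every closed local geodesic in $P^\circ$ has length at least $2\pi$. Equality holds only for the dual cycle around an ideal vertex.
\end{theorem}

\section{The degree of the angle map}

Throughout this section $S$ and $\theta$ satisfy the hypotheses of Theorem \ref{angles}. Fix $\kappa\in(2\pi/3,\pi)$ larger than every $\theta_e$, and put $\theta^s_e=(1-s)\theta_e+s\kappa$ for $s\in[0,1]$.

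\begin{lemma}\label{ineq}
The following hold for all $s\in[0,1]$.
\begin{enumerate}
\item[(a)] $\theta^s(\delta t)\ge2\pi$ for $t\in S$, and $\theta^s(\delta U)>2\pi$ for every nontrivial bond.
\item[(b)] $2\theta^s_e<\theta^s(\delta u)$ for every $u\in V$ and $e\in\delta u$.
\item[(c)] Let $\delta U$ be a nontrivial bond and let $q\notin U$ be adjacent to $U$. If $W=V\setminus(U\cup\{q\})$ meets $S$, then $\theta^s(U,W)>\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\theta^s\ge\theta$. For $e=uv$, the set $\delta\{u,v\}$ is a nontrivial bond, so
$$\theta(\delta u)+\theta(\delta v)-2\theta_e>2\pi\ge\theta(\delta v).$$
This is (b) for $s=0$. It is clear for $s=1$, and follows for all $s$ by linearity.

In (c), let $W'$ be a component of $W$ which meets $S$. Then $\delta W'$ is a bond, so $\theta(\delta W)\ge\theta(\delta W')\ge2\pi$. Hence $2\theta(U,W)=\theta(\delta U)+\theta(\delta W)-\theta(\delta q)>2\pi$.
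\end{proof}

\begin{proposition}\label{compact}
The set of $(K,s)\in M(G)\times[0,1]$ with $\Theta(K)=\theta^s$ is compact.
\end{proposition}

\begin{proof}
Let $K_n$ be visible realizations with vertices $p_v^n$ and angles $\theta^{s_n}$, where $s_n\to s$. By Lemma \ref{basic}(c), no vertex lies in $-\bar C$. We pass to subsequences freely.

\smallskip
\emph{Step 1. Normalization.} Fix distinct $t_1,t_2,t_3\in S$. At each $t_i$ choose an edge whose other end is not one of these three vertices. Let $\zeta_i$ span the first ray of $\bar C$ met along this edge, starting from $t_i$. These are three distinct null rays. After applying isometries, they do not depend on $n$. We have
\begin{equation}\label{zeta}
\ip{p^n_{t_i}}{\zeta_i}\ge0,\qquad \ip{p^n_v}{\zeta_i}<0\quad\text{if $v\ne t_i$ and $p^n_v$ is spacelike.}
\end{equation}
The first inequality holds by the choice of $\zeta_i$. The second holds because $\zeta_i+\mu p_v^n\in C$ for some $\mu>0$. This is clear if $v$ is the other end of the chosen edge, and is Lemma \ref{basic}(b) otherwise.

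Let the ray of $p^n_v$ converge to the ray of $p_v\neq0$, and let $K$ be the cone generated by the $p_v$. If $p_v\in-\bar C$, then $p_v^n$ is spacelike for large $n$, so $\ip{p_v}{\zeta_i}\le0$ for two values of $i$. This is impossible. Hence $p_v$ either lies in $\bar C$ or is spacelike. In the second case we call $v$ \emph{outer} and scale $p_v$ to be a unit vector. By Lemma \ref{basic}(d),
\begin{equation}\label{outer}
p_u+p_v\in\bar C\quad\text{for distinct outer vertices $u,v$.}
\end{equation}
We record four consequences of \eqref{zeta} and \eqref{outer}.
\begin{enumerate}
\item[(i)] If $t_i$ is not outer, then $p_{t_i}$ spans the ray of $\zeta_i$.
\item[(ii)] By pairing off outer terms, any nonnegative combination of the $p_v$ becomes a sum of vectors of $\bar C$ and at most one term $\lambda p_q$, with $q$ outer and $\lambda>0$.
\item[(iii)] If $\xi\in\bar C$ is null, then $\xi$ and the $p_v$ lying in $\xi^\perp$ span a space of dimension at most $2$. Indeed, two outer vectors in $\xi^\perp$ have their sum in $\R\xi$.
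\item[(iv)] If $\xi\in\bar C$ and $\ip\xi{p_q}\ge0$ for an outer $q$, then $\ip\xi{p_v}\le-\ip\xi{p_q}$ for every other outer $v$.
\end{enumerate}

We may assume that the hyperplanes of the faces converge. Call a face \emph{steady} if its limit hyperplane contains a timelike vector. Its unit normal then converges. Call an edge $e$ \emph{steady} if both its faces are. In that case the two limit normals have product $\cos\theta^s_e\in(-1,1)$. So the two limit hyperplanes are distinct, and their intersection contains timelike vectors. An edge $uv$ is steady whenever the span of $p_u$ and $p_v$ contains a timelike vector.

\smallskip
\emph{Step 2. $K$ contains no line.} Otherwise a nontrivial nonnegative combination of the $p_v$ vanishes. The pairing in (ii) then gives outer vertices $q,q'$ with $p_{q'}=-p_q$. By \eqref{outer} there is no third outer vertex. Every limit hyperplane contains $p_q$.

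Let $uv$ be an edge of $G-\{q,q'\}$ whose ends have different limit rays. It is steady, so its two limit hyperplanes meet exactly in the span of $p_u$ and $p_v$. This span therefore contains $p_q$. Since $G-\{q,q'\}$ is connected, all the $p_v$ lie in one $2$-dimensional space $\Pi$.

If $q,q'\in\{t_1,t_2,t_3\}$, then no chosen edge joins $q$ to $q'$. So $\Pi$ contains the three null rays $\zeta_i$, which is impossible. Otherwise, say $t_1$ and $t_2$ are not outer. Then $\zeta_1,\zeta_2$ span $\Pi$ by (i), and both are orthogonal to $p_q$ by \eqref{zeta}. This is impossible because $p_q\in\Pi$ is a unit vector.

It follows that $K_n\to K$ as polytopes in a suitable affine chart. In particular $K$ contains the $\zeta_i$, so $\dim K\ge3$.

\smallskip
\emph{Step 3. Only one vertex converges to each extreme ray.} Let $\xi$ span an extreme ray of $K$, and let $U$ be the set of vertices converging to it. Suppose that $|U|\ge2$. Then $\xi\in\bar C$ by \eqref{outer}, and $U$ contains at most one $t_i$ by (i).

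Choose a linear hyperplane $\Sigma$ which strictly separates $\xi$ from all other limit rays. The vertices of a polytope on either side of a plane form a connected set, so $\delta U$ is a nontrivial bond. For large $n$, the section $K_n\cap\Sigma$ is a cone over a convex polygon whose corners are the edges of $\delta U$.

Take $\eta$ as in \eqref{crofton}, and let $\eta'\in\Sigma$ differ from $\eta$ by a multiple of $\xi$. The sides $f$ of the polygon with $\ip{N_f}{\eta'}>0$ are consecutive. So the sign of $\ip{N_f}{\eta'}$ is reversed at no more than two corners. The limit normals of the steady sides are orthogonal to $\xi$, so they take the same values on $\eta$ and $\eta'$. By \eqref{crofton}, the sum of $\theta^s$ over the steady edges of $\delta U$ is at most $2\pi$.

By Lemma \ref{ineq}(a), some edge from $U$ to a vertex $q\notin U$ is not steady. Hence $\xi$ is null, $q$ is outer and $\ip\xi{p_q}=0$. Put $W=V\setminus(U\cup\{q\})$, which meets $S$. We have $\ip\xi{p_v}<0$ for every $v\in W$. For outer $v$ this follows from (iv), since equality would put $p_v+p_q$ on the extreme ray of $\xi$. Thus all edges from $U$ to $W$ are steady, and the plane $\xi^\perp\cap\Sigma$ supports $K\cap\Sigma$ along a single ray $\rho$.

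Now $\eta'$ lies in this supporting plane, and almost surely is not parallel to $\rho$. Project $\Sigma$ along $\eta'$. The image of $K\cap\Sigma$ is a sector of angle less than $\pi$. One of its boundary rays is the image of $\rho$ and of no other ray of $K\cap\Sigma$. A corner of $K_n\cap\Sigma$ at which the sign is reversed projects to a boundary ray of the image of $K_n\cap\Sigma$, and two such corners project to different rays. The corners given by edges from $U$ to $W$ do not converge to $\rho$. So for large $n$ the sign is reversed at no more than one of them. By \eqref{crofton} we get $\theta^s(U,W)\le\pi$, contrary to Lemma \ref{ineq}(c).

\smallskip
\emph{Step 4. Every $p_v$ spans an extreme ray.} If an outer $p_v$ were a nonnegative combination of the others, then (ii) and \eqref{outer} would put a positive multiple of $p_v$ in $\bar C$. So outer vertices give extreme rays.

Suppose that some $p_v$ lies in the relative interior of a face $\Phi$ of $K$ of dimension at least $2$, where we allow $\Phi=K$. Let $Y$ be the set of all vertices with limits in this relative interior. Consider an edge $uw$ with $u\in Y$ and $w\notin Y$. We claim that $\dim\Phi=2$ and $p_w\in\Phi$.

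If the edge is steady, its two limit hyperplanes are distinct, and both contain $\Phi$ and $p_w$. This gives the claim. If it is not steady, then $\xi=p_u$ is null, $w$ is outer and $\ip\xi{p_w}=0$. By (iv) the hyperplane $\xi^\perp$ supports $K$, so it contains $\Phi$. The claim then follows from (iii).

By Step 3, the set $Y$ has at most two neighbors, namely the vertices converging to the two boundary rays of $\Phi$. Since $\dim K\ge3$, some vertex has its limit outside $\Phi$. This contradicts the $3$-connectivity of $G$.

\smallskip
\emph{Step 5. $K$ is a visible realization of $G$.} The $p_v$ now span distinct extreme rays, so the limit of each face spans a hyperplane. This hyperplane contains a nonzero vector of $\bar C$, and by (iii) it is not tangent to $\bar C$. Hence all faces are steady. It follows that $\dim K=4$, that each edge of $G$ gives an edge of $K$, and that each facial cycle of $G$ bounds a facet of $K$. The set of facets obtained in this way is closed under adjacency, so $K\in R(G)$.

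Suppose that an edge $uq$ of $K$ misses $C$. It contains a ray of $\bar C$, and its span contains timelike vectors. So it meets $\bar C$ only at one end, say at the null vector $\xi=p_u$, and $\ip\xi{p_q}>0$. By (iv), $\ip\xi{p_v}<0$ for every other neighbor $v$ of $u$.

Take $\Sigma$ and $\eta'$ as in Step 3. The plane $\xi^\perp\cap\Sigma$ contains $\eta'$ and separates the corner $uq$ of $K\cap\Sigma$ from the other corners. Almost surely, either the sign of $\ip{N_f}{\eta'}$ is reversed nowhere, or it is reversed at one corner on each side of this plane. By \eqref{crofton}, $\theta^s_{uq}$ equals the sum of the other angles at $u$. This contradicts Lemma \ref{ineq}(b).

Thus $K$ is visible, and $K_n\to K$ in $M(G)$.
\end{proof}

For $K\in R(G)$, put $r_v(K)=\ip{p_v}{p_v}$, where $p_v$ is scaled to have Euclidean length $1$.

\begin{corollary}\label{degree}
The fiber $\Theta^{-1}(\theta)$ is compact and nonempty. Let $Z\subset M(G)$ be a compact neighborhood of it, and let $S'\subset S$ with $S'\ne V$. Then every continuous map $Z\to\R^{S'}$ which is sufficiently close to $(r_t)_{t\in S'}$ has a zero.
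\end{corollary}

\begin{proof}
By Theorem \ref{BB} and invariance of domain, $\Theta$ is a homeomorphism over $(2\pi/3,\pi)^E$. So its degree modulo $2$ at $\theta^1$ is $1$. By Proposition \ref{compact} and homotopy invariance, the same holds at $\theta$.

The linear forms $\alpha\mapsto\alpha(\delta t)$ on $\R^E$, for $t\in S'$, are independent. Indeed, a relation is a function $y$ on $V$ which vanishes outside $S'$ and satisfies $y_u+y_v=0$ on every edge. Such a function is zero. Complete these forms to a coordinate system by a linear map $L$. The map
$$\Big(\big(\Theta(\cdot)(\delta t)-2\pi\big)_{t\in S'},\ L(\Theta(\cdot)-\theta)\Big)$$
has odd degree at $0$ on $Z$. By Lemma \ref{basic}(a), its first coordinates have the same signs as the $r_t$. The straight line homotopy which replaces them by the $r_t$ does not change the zero set, and so preserves the degree. Small perturbations preserve it as well.
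\end{proof}

\section{Contractions of polyhedral graphs}

An \emph{$S$-quotient} of a graph is a simple graph obtained by contracting disjoint connected sets of vertices which avoid $S$, and merging parallel edges.

\subsection{Undoing a contraction}
The constructions in this subsection are parametrized versions of the inductive steps in Steinitz's theorem. The count in the first proof is Steinitz's argument for the smoothness of realization spaces.

\begin{lemma}\label{chord}
Let $G$ and $H$ be polyhedral graphs. Suppose that $G$ is obtained from $H$ by drawing an edge across a face, where each end is either a vertex of $H$ or a new vertex subdividing an edge. Let $Z\subset R(H)$ be compact, and choose positions for the new vertices in the interiors of their edges, continuously on $Z$. Then for every $\epsilon>0$ there is a continuous map $Z\to R(G)$ which moves all vertices and face hyperplanes by less than $\epsilon$.
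\end{lemma}

\begin{proof}
Let $X$ be the set of collections of Euclidean unit vectors $p_v$ and covectors $h_f$ such that $h_f(p_v)=0$ whenever $v$ lies on $f$ in $G$. These are $2|E|$ equations in $3|E|+6$ unknowns. Each $K\in Z$ gives a point of $X$ at which the two halves $f_1,f_2$ of the divided face have the same covector.

We claim that the linearized equations are independent at this point. A dependence is a nonzero function $\sigma$ on the incident pairs such that $\sum_f\sigma_{vf}h_f=0$ for all $v$ and $\sum_v\sigma_{vf}p_v=0$ for all $f$. Its support is a simple planar bipartite graph of minimum degree at least $2$. By Euler's formula, the sum of $4-\deg$ over its nodes is at least $8$.

In a polytope, any three vertices of a face are linearly independent, and so are any three faces at a vertex. So the nodes have degree at least $4$, with two kinds of exceptions. The two ends of the new edge have degree at least $2$. The at most two faces on the far side of a subdivided edge have degree at least $3$. The sum is therefore at most $6$, which proves the claim. The same count, without exceptions, shows that $R(H)$ is cut out transversally and has dimension $|E(H)|+6$.

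Near our points, $X$ is thus a manifold of dimension $|E|+6$. The subset $X_0$ where $h_{f_1}=h_{f_2}$ consists of realizations of $H$ with marked new vertices, and has codimension $1$. Let $w$ be a vertex of $f_2$ which is not an end of the new edge, and put $\beta=h_{f_1}(p_w)$.

For a tangent vector to $X$ at a point of $X_0$, put $\ell=\dot h_{f_1}-\dot h_{f_2}$. This covector vanishes at both ends of the new edge, and $\dot\beta=\ell(p_w)$. If $\dot\beta=0$, then $\ell$ vanishes on the divided face. It is also orthogonal to $h_{f_1}$, so $\ell=0$ and the vector is tangent to $X_0$. Hence $d\beta\ne0$ on $X$.

Flow for a short time along $-\operatorname{grad}\beta$. Initially $\ell$ is negative on the $f_2$ side of the new edge and positive on the $f_1$ side. Hence, uniformly on $Z$, we obtain $h_f(p_v)<0$ for all non-incident pairs. Such a point of $X$ is a realization of $G$.
\end{proof}

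\begin{lemma}\label{expand}
Let $H$ be a polyhedral $S$-quotient of $G$, let $Z\subset R(H)$ be compact, and let $\epsilon>0$. There is a continuous map $\Psi:Z\to R(G)$ such that
\begin{enumerate}
\item[(a)] each vertex $t\in S$ of $\Psi(K)$ is within $\epsilon$ of the vertex $t$ of $K$, and
\item[(b)] every other vertex of $\Psi(K)$ is within $\epsilon$ of a vertex of $K$ not in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|E|$. Assume $G\ne H$, and let $e=uv$ be an edge inside one of the contracted sets. If $G/e$, with parallel edges merged, is $3$-connected, then $H$ is an $S$-quotient of it. The dual of $G$ is obtained from its dual by drawing an edge across a face. So induction and Lemma \ref{chord}, applied to the dual cones, give $\Psi$.

Otherwise there is a vertex $x$ such that $G-\{u,v,x\}$ is disconnected. By planarity it has two components $Y$ and $Y'$, each adjacent to all of $u,v,x$. Since $H$ is $3$-connected, one of them, say $Y$, lies in the union of the sets contracted to the images of $u$ and $x$. Moving all of $Y$ into the set of $u$ does not change $H$. After this move, that set is connected without the edge $e$.

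Let $G'$ be obtained from $G-e$ by suppressing vertices of degree $2$. It is polyhedral, by the following standard argument. If two vertices $y,y'$ disconnect $G-e$, they separate $u$ from $v$, so we may take $y\in Y$ and $y'\in Y'$. Say $x$ is on the side of $v$. Any other vertex on the side of $u$ would be cut off in $G$ by $\{u,y\}$ or $\{u,y'\}$. So that side is the single vertex $u$, which has degree $2$ in $G-e$.

Suppress $u$ and $v$, when necessary, by merging them with their neighbors in $Y$. This shows that $H$ is an $S$-quotient of $G'$. Apply the induction hypothesis to $G'$, and then Lemma \ref{chord}, placing each new vertex close to its neighbor in $Y$.
\end{proof}

\subsection{Contracting the weights}
Let $H$ be a connected graph containing $S$, where $|S|\ge3$. Call a positive function $\theta$ on its edges \emph{admissible} if it satisfies (A), and if $\theta(\delta U)>2\pi$ whenever both $U$ and its complement meet $S$ and have at least two vertices. Every cut which separates two vertices of $S$ contains a bond which separates them. So the weights in Theorem \ref{main} are admissible.

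\begin{lemma}\label{minimal}
Suppose that $G$ has an admissible function. Let $H$ be an $S$-quotient with the fewest vertices among those which have one, and let $\theta$ be admissible on $H$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $H$ is polyhedral, and $(H,S,\theta)$ satisfies the hypotheses of Theorem \ref{angles}.
\item[(b)] The set $U=V\setminus S$ is connected in $G$, has at least two vertices, and there are constants $y_t$ with $\sum_{t\in S}y_t=1$ such that
\begin{equation}\label{forced}
\alpha(\delta U)=\sum_{t\in S}y_t\,\alpha(\delta t)\quad\text{for all }\alpha\in\R^E.
\end{equation}
Moreover, $H_0=G/U$ is polyhedral and has weights satisfying the hypotheses of Theorem \ref{angles} with all vertices ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $H$ has at least four vertices. For every admissible function on $H$,
\begin{equation}\label{min}
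\theta(\delta U)\ge2\pi\quad\text{if $U$ is connected, $|U|\ge2$ and $U\cap S=\emptyset$.}
\end{equation}
Otherwise we could contract $U$ and add the weights of parallel edges.

Suppose that a set $X$ of at most two vertices disconnects $H$. If a component $Y$ misses $S$, choose $x\in X$ with $\theta(Y,x)$ largest. Then $\theta(\delta(Y\cup\{x\}))\le\theta(\delta x)$. This contradicts \eqref{min} if $x\notin S$, and admissibility if $x\in S$. So every component meets $S$ and has $\theta(\delta Y)\ge2\pi$. The total weight at $X$ is at most $4\pi$. Hence there are exactly two components, both are single vertices, and $H$ is a $4$-cycle with all vertices in $S$. Its two nontrivial bonds have total weight $4\pi$, which contradicts admissibility. Thus $H$ is polyhedral.

For an edge $uv$ we have $2\theta_{uv}=\theta(\delta u)+\theta(\delta v)-\theta(\delta\{u,v\})$. This is less than $2\pi$, by \eqref{min} if $u,v\notin S$ and by admissibility otherwise. So (a) holds unless some nontrivial bond has $\theta(\delta U)=2\pi$ and $U\cap S=\emptyset$.

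Suppose that there is such a bond. The admissible functions form an open subset of the affine space given by $\theta(\delta t)=2\pi$ for $t\in S$. By \eqref{min}, the form $\theta(\delta U)$ attains a minimum on this open set, so it is constant there. This gives \eqref{forced} on $H$, with $\sum y_t=1$. Extend $y$ by $-1$ on $U$ and by $0$ on the remaining vertices. Then $y_a+y_b=0$ for every edge $ab$ not inside $U$. Since $H$ is connected, there are no remaining vertices. So $U$ is the complement of $S$, and \eqref{forced} lifts to $G$.

Finally, the summed weights on $H_0=H/U$ are admissible when $S$ is replaced by the whole vertex set of $H_0$. The second and third paragraphs of this proof then apply to $H_0$, where \eqref{min} is vacuous.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{angles}]
By Corollary \ref{degree} there is a visible realization with angles $\theta$. By Lemma \ref{basic}(a) and (c), its vertices in $S$ are future null rays and its other vertices lie in $C$.
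\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P$ be a polyhedron of finite volume with ideal vertex set $S$. We show that its dihedral angles satisfy (A) and (B). The first is Lemma \ref{basic}(a). A bond with vertices of $S$ on both sides is a simple loop of length $\theta(\delta U)$ in $P^\circ$. It is not contractible, because there is a removed disk on each side. A shortest loop in its free homotopy class is a closed local geodesic. By Theorem \ref{CD}, $\theta(\delta U)\ge2\pi$. If equality holds, the loop itself is shortest, so it is the dual cycle around an ideal vertex and the bond is trivial. This proves (B).

Conversely, suppose that (A) and (B) have a solution. If $S=V$, then Theorem \ref{angles} applies. Otherwise we use the two cases of Lemma \ref{minimal}.

\smallskip
\emph{Case (a).} Choose a compact neighborhood $Z\subset M(H)$ of $\Theta^{-1}(\theta)$ on which the vertices outside $S$ lie in $C$ and all vertices have $x_0>0$. Take $\Psi$ from Lemma \ref{expand} with $\epsilon$ small. By Corollary \ref{degree}, the map $(r_t\circ\Psi)_{t\in S}$ vanishes at some $K\in Z$. The realization $\Psi(K)$ of $G$ has $S$ on the sphere and all other vertices inside.

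\smallskip
\emph{Case (b).} Let $u$ be the vertex of $H_0$ obtained from $U=V\setminus S$. The fiber of $\Theta$ over the given weights on $H_0$ consists of ideal polyhedra. For each of them there is a hyperplane $\Sigma$ which strictly separates $u$ from $S$ and meets the cone only in rays of $C$. This is an open condition. So we can choose a compact neighborhood $Z$ of the fiber, and then $\epsilon$, so that every $\Psi(K)$ with $K\in Z$ has such a hyperplane separating $U$ from $S$.

Apply Corollary \ref{degree} to $H_0$ with $S'=S$. For small $\epsilon$ we obtain $K'=\Psi(K)\in R(G)$ whose vertices in $S$ are ideal. Every edge at $S$ meets $C$, and the angle sum at each $t\in S$ is $2\pi$. By \eqref{forced}, the angles of $K'$ on $\delta U$ add up to exactly $2\pi$.

It remains to show that all vertices of $U$ lie in $C$. Suppose not. Let $P'$ be the convex hull of the parts of the edges of $K'$ which lie in the closed ball. It is a polyhedron of finite volume, and it coincides with $K'$ on the side of $\Sigma$ containing $S$. Since $U$ is connected, some edge of $K'$ reaches the sphere on the other side. So $P'$ has an ideal vertex $\zeta$ there.

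The edges of $P'$ which cross $\Sigma$ form a bond with angle sum $2\pi$ and with ideal vertices on both sides. By the first part of the proof, this bond is trivial. Hence all edges of $\delta U$ pass through $\zeta$, and so they have a common vertex in $U$. As $|U|\ge2$, this is a cut vertex of $G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{informal}]
Only the algorithm for $|S|\ge3$ remains. It follows the method of Hodgson--Rivin--Smith \cite{HRS} for $S=V$. Measure angles in units of $\pi$, and replace (B) by the equivalent cut inequalities in the definition of admissibility. Maximize a common slack in all strict inequalities. The set $S$ is inscribable exactly when a positive slack is feasible.

A violated cut inequality can be found by $O(|V|^4)$ minimum cut computations. In each of them two vertices, at least one from $S$, are prescribed on each side. The ellipsoid method \cite{GLS} therefore solves this linear program in polynomial time.
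\end{proof}

\section{Consequences and examples}

\subsection{Subsets of inscribable sets}
A vertex cannot simply be pushed into the ball, because the faces must stay planar. Nevertheless, there is only one obstruction to making an inscribable set smaller.

\begin{corollary}\label{subsets}
Let $S$ be inscribable and $S'\subset S$. Then $S'$ fails to be inscribable exactly when $S=V$, the graph $G$ is bipartite, and $V\setminus S'$ is a nonempty subset of one color class. In particular, every set of vertices of a $4$-connected planar graph is inscribable.
\end{corollary}

\begin{proof}
We may assume $|S'|\ge3$ and $S'\neq S$. Let $\theta$ satisfy (A) and (B) for $S$. It suffices to perturb $\theta$ so that the sums at $S\setminus S'$ decrease and those at $S'$ stay fixed. As in the proof of Corollary \ref{degree}, the sums at $S$ are independent unless $S=V$ and $G$ is bipartite. In that case the only relation is that the two color classes have equal total sums. So the perturbation exists if $V\setminus S'$ meets both classes. If it meets only one, then (A) has no solution for $S'$, because the classes have equal size.

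A $4$-connected planar graph is not bipartite, by Euler's formula. Its whole vertex set is inscribable by a theorem of Dillencourt--Smith \cite{DS}.
\end{proof}

For example, seven vertices of the cube do not form an inscribable set, in agreement with Miquel's theorem. They do form one after the eighth vertex is truncated. Condition (A) then forces the bond around the new triangle to have weight exactly $2\pi$. This is the situation of Lemma \ref{minimal}(b), and it shows that (B) cannot be replaced by (B$'$) in Theorem \ref{main}.

\subsection{Separating sets}
Obstructions of the kind found by Steinitz follow at once from the linear conditions.

\begin{corollary}
Let $S$ be inscribable with $|S|\ge3$, and suppose that $S\ne V$ or that $G$ is not bipartite. If $X\subset V$ and $|X|=k\ge2$, then at most $k-1$ components of $G-X$ meet $S$.
\end{corollary}

\begin{proof}
Suppose that $k$ components $Y_i$ meet $S$. Then
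$$2\pi k\le\sum_i\theta(\delta Y_i)\le\sum_{x\in X}\theta(\delta x)\le2\pi k.$$
Equality forces each $Y_i$ to be a single vertex, $X$ to lie in $S$, and every edge at $X$ to end in some $Y_i$. Hence $S=V$ and $G$ is bipartite.
\end{proof}

Two questions are not settled here. Theorem \ref{main} turns the problem of Gr\"unbaum--Jucovi\v c on the size of a largest inscribable set into a problem about weighted graphs, but we do not determine its growth rate. We also do not know whether the realizations of a given pair $(G,S)$ with a given orientation form a space homotopy equivalent to $SO(3)$, as they do in \cite{LWZ}.

\end{document}
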